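\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\Cm{\mathbb{C}}
\def\I{\mathbb{I}}
\def\J{\mathbb{J}}
\def\q{\mathfrak{q}}
\def\n{\mathfrak{N}}
\def\m{\mathfrak{M}}
\def\Qb{\overline{\Q}}
\def\Qpb{\overline{\Q}_p}
\def\mup{\mu_{p^\infty}}
\def\ra{\rightarrow}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Algebraic independence of Hecke eigenvalues]{Algebraic independence of Hecke eigenvalues in $p$-adic families of automorphic forms}
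\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fourier coefficients $a_\ell$ of a Hida family without complex multiplication, for all primes $\ell$ not dividing the tame level, are algebraically independent over the field of rational functions of the weight variable. We also prove the algebraic independence of the normalized Hecke eigenvalues on every non-CM component of the cuspidal eigencurve, and in non-CM Hida families of Hilbert modular forms when $p$ has a place of degree one. The proof counts the Galois conjugates of the classical points in two ways.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
After the works of Hida \cite{H1} and Coleman-Mazur \cite{CM}, eigenvarieties have been constructed for many groups. In particular, Shen \cite{Sh} used the method of Andreatta-Iovita-Pilloni \cite{AIP} to construct partial eigenvarieties for unitary Shimura varieties of signature $(1,n-1)$, letting the weight vary at one $p$-adic place with completion $\Q_p$. There has been much progress on the geometry of eigenvarieties and on classicality, see for example \cite{BHS}, \cite{Z} and \cite{J}.

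An eigenvariety $\mathcal{E}$ comes with a homomorphism from the abstract Hecke algebra to $\mathcal{O}(\mathcal{E})$. In this paper we study the kernel of its restriction to a single irreducible component. In other words, we ask which polynomial relations the Hecke eigenvalues can satisfy along one $p$-adic family. A family with complex multiplication (CM) satisfies $a_\ell=0$ for half of the primes $\ell$. We show that, for $GL_2$, the other families satisfy no relation at all.

The difficult case is the ordinary one. A Hida family has only a bounded number of members of each weight and character, so the equidistribution theorems for Hecke eigenvalues say nothing about it. Hida studied the Hecke fields of its members in \cite{H3}, and proved transcendence results for Hecke operators in \cite{H4}. Calegari and Sardari \cite{CS} proved that only finitely many non-CM eigenforms of a fixed level prime to $\ell$ have $a_\ell=0$, which excludes this particular relation. To our knowledge, the algebraic independence of two prescribed coefficients, say $a_2$ and $a_3$ in the $11$-adic family through $\Delta$, was not known.

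Let $p$ be any prime, $O$ the ring of integers of a large finite extension of $\Q_p$, and $\Lambda=O[[X]]$, where $1+X$ corresponds to the generator $\gamma=1+2p$ of $1+2p\Z_p$. If $\alpha,\beta$ are the Hecke parameters of a form or of a family at an unramified prime $\q$, we put
\[b_\q=\frac{(\alpha+\beta)^2}{\alpha\beta}.\]
This quantity does not change under twisting. A family has CM if there is a totally imaginary quadratic extension of the base field such that $b_\q=0$ for all the unramified primes $\q$ which are inert in it. Our main theorem is as follows.

\begin{theorem}\label{main}
\begin{enumerate}
\item Let $\sum a_nq^n$ be a cuspidal Hida family of tame level $N$ without CM. Then the variable $X$ and the coefficients $a_\ell$, where $\ell$ runs through all the primes not dividing $N$ (including $p$), are algebraically independent over $\Qpb$.
\item Let $\mathcal{C}$ be an irreducible component without CM of the cuspidal eigencurve of tame level $N$. Then the functions $b_\ell$ on $\mathcal{C}$, for $\ell\nmid Np$, are algebraically independent over $\Qpb$.
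\item Let $F$ be a totally real field which has a place $v$ with $F_v=\Q_p$. On any irreducible component without CM of the cuspidal nearly ordinary Hecke algebra of $GL_2/F$ of tame level $\n$, the elements $b_\q$, for $\q\nmid p\n$, are algebraically independent over $\Qpb$. The same holds on any one-variable subfamily without CM along which the weight varies only at $v$ (see Example \ref{hilbert}).
\end{enumerate}
\end{theorem}

The subfamilies in (3) are the analogues for $GL_2$ of the ordinary families of \cite{Sh} with $n=2$. A nonzero function on a one-variable Hida family has only finitely many zeros, and there are only countably many polynomials over $\Q$. So we get the following consequences for the members of a family.

\begin{corollary}
\begin{enumerate}
\item In a one-variable family as in Theorem \ref{main} (1) or (3), any given nontrivial polynomial relation between the $b_\q$ holds for only finitely many members. In particular, for each $\q$ not dividing $p$ and the level, all but finitely many members have a nonzero Hecke eigenvalue and two distinct Hecke parameters at $\q$.
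\item For all but countably many $\Qpb$-points $x$ of a family as in Theorem \ref{main} (1), the numbers $x(a_\ell)$, $\ell\nmid N$, are algebraically independent over $\Q$.
\end{enumerate}
\end{corollary}

For elliptic modular forms of weight at least two, the Hecke parameters are conjectured to be always distinct, see \cite{CEd}.

The idea of the proof is to leave the family. We may assume that a relation has rational coefficients. Then it holds for all the Galois conjugates of the classical members, although these conjugates need not be ordinary. We show that in a fixed weight and in level $v^m$, only $O(p^m)$ principal series eigenforms up to twist can satisfy a given relation. A member whose character has order $p^m$ already has about $p^m$ conjugates coming from the cyclotomic field. So the relation forces the Hecke fields to have bounded degree over the cyclotomic field, \emph{in every weight}. By comparing the different weights, we show that this happens only for CM families.

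Several of the tools come from earlier works. The use of Harris's theorem on Iwasawa modules \cite{Ha} to bound spaces of automorphic forms is due to Calegari-Emerton \cite{CE}, and the moment computation in section 3 is a form of Serre's equidistribution theorem \cite{Se}. The principle that small Hecke fields over $\Q(\mup)$ characterize CM families is due to Hida \cite{H3}. We prove the version which we need without using his results. Bounded sums of roots of unity were used in ordinary families by Stubley \cite{St}, and the rigidity of torsion points on formal tori goes back to Monsky \cite{Mo}, see also Serban \cite{Ser}. We do not obtain the analogous theorem for unitary groups in $n\geq 3$ variables, see Remark \ref{higher}.

In section 2 we recall some facts on Hilbert eigenforms and define the families to be studied. In section 3 we count the eigenforms which satisfy a given relation. In section 4 we prove the growth of Hecke fields. In section 5 we combine these results and prove the main theorem.

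\section{Eigenforms and $p$-adic families}
\subsection{Hilbert eigenforms}
We view $\Qb$ as a subfield of both $\Cm$ and $\Qpb$. Let $F$ be a totally real field of degree $d$, with Galois closure $\widetilde F$, and let $v$ be a place with $F_v=\Q_p$. By an \emph{eigenform} we mean the cuspidal automorphic representation $\pi$ of $GL_2(\A_F)$ attached to a Hilbert newform whose weights $(k_\sigma)_{\sigma:F\hookrightarrow\R}$ are at least $2$ and have the same parity. Put $w(\pi)=\max k_\sigma$. If $\pi_v$ is an irreducible principal series, induced from characters $\mu_1,\mu_2$, we call $\mu=(\mu_1/\mu_2)|_{\Z_p^\times}$ its \emph{ratio}. It is well defined up to inversion. We will use the following standard facts.

\begin{itemize}
\item[(E1)] If $\pi_\q$ is unramified, then $N\q^{w(\pi)}b_\q(\pi)$ is an algebraic integer (\cite{Shi}, section 2). By unitarity, $b_\q(\pi)$ is real and lies in $[0,4N\q]$.
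\item[(E2)] For $g\in\Gal(\Qb/\Q)$ there is an eigenform $\pi^g$ of the same conductor with $b_\q(\pi^g)=g(b_\q(\pi))$ (loc. cit.). If $\pi_v$ is a principal series of ratio $\mu$, then $\pi^g_v$ is a principal series of ratio $g\circ\mu$. If $g$ fixes $\widetilde F$, then $\pi^g$ has the same weight as $\pi$.
\item[(E3)] If $b_\q(\pi)=b_\q(\pi')$ for almost all $\q$, then $\pi'$ is a twist of $\pi$ by a character (\cite{Ra}, Theorem 4.1.2).
\end{itemize}
In particular $b_\q(\pi)$ is totally real, with all its conjugates in $[0,4N\q]$.

\begin{lemma}\label{cheb}
Let $\pi_1,\dots,\pi_h$ be eigenforms without CM and with distinct weights. Let $Q$ be a nonzero polynomial in $h$ variables over $\Qb$. Then the primes $\q$ with $Q(b_\q(\pi_1),\dots,b_\q(\pi_h))=0$ have density zero.
\end{lemma}
\begin{proof}
Take a large prime $l$, and let $\rho_i:\Gal(\Qb/F)\ra PGL_2(\Qb_l)$ be the projective Galois representation attached to $\pi_i$ (\cite{Ta}). Its image is Zariski dense, since $\pi_i$ has no CM (see for example \cite{Di}, section 3). For $i\neq j$ the representations $\rho_i$ and $\rho_j$ are not conjugate, by (E3). Since $PGL_2$ is simple and has only inner automorphisms, Goursat's lemma shows that the image $\mathcal{G}$ of $(\rho_1,\dots,\rho_h)$ is Zariski dense in $PGL_2^h$. This group is connected, so every open subset of $\mathcal{G}$ is Zariski dense too. Hence the analytic function $Q(\mathrm{tr}^2/\det,\dots,\mathrm{tr}^2/\det)$ vanishes on no open subset of $\mathcal{G}$, and its zero set is closed of measure zero. We conclude by Chebotarev's theorem.
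\end{proof}

\subsection{Families}
Put $t=1+X\in\Lambda$. For $s\in\Z_p$ we have the unit $t^s\in\Z_p[[X]]$. The letter $\zeta$ will always denote an element of $\mup$.

\begin{definition}\label{family}
Let $\I$ be a finite torsion free $\Lambda$-algebra such that $\J=\I\otimes_O\Qpb$ is a domain, and let $\n$ be an ideal of $O_F$ prime to $v$. A \emph{family} is a collection of elements $b_\q\in\I$, for $\q\nmid p\n$, with the following property. There is an integer $c\geq1$ such that for every integer $k\geq c$ and every $\zeta$ of order $p^m\geq p^c$, there are a point $x_{k,\zeta}:\J\ra\Qpb$ with $x_{k,\zeta}(t)=\gamma^k\zeta$ and an eigenform $\pi_{k,\zeta}$ satisfying:
\begin{enumerate}
\item $x_{k,\zeta}(b_\q)=b_\q(\pi_{k,\zeta})$ for all $\q\nmid p\n$, and the conductor of $\pi_{k,\zeta}$ divides $\n v^\infty$;
\item the weight of $\pi_{k,\zeta}$ depends only on $k$, different $k$ give different weights, and $w(\pi_{k,\zeta})\leq ck$;
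\item the component of $\pi_{k,\zeta}$ at $v$ is a principal series, whose ratio has conductor $p^{m'}$ with $|m'-m|\leq c$.
\end{enumerate}
We fix these points and call them the \emph{arithmetic points}. We put
\[L_{k,\zeta}=\Q\big(\zeta,\ b_\q(\pi_{k,\zeta}):\q\nmid p\n\big),\]
which is a number field.
\end{definition}

\begin{example}\label{elliptic}
Let $F=\Q$, and let $\sum a_nq^n\in\I[[q]]$ be a cuspidal Hida family (\cite{H1}). After enlarging $O$ we may assume that $\J$ is a domain. For $k\geq2$ and $m\geq2$, a point $x$ above $\gamma^k\zeta$ gives an ordinary eigenform of weight $k$, and the $p$-part of its character sends $\gamma$ to $\zeta$. Its component at $p$ is a principal series with one unramified inducing character, and the complex absolute value of $x(a_p)$ is $p^{(k-1)/2}$. For $\ell\neq p$ define $s(\ell)\in\Z_p$ by the condition that $\ell\gamma^{-s(\ell)}$ is a root of unity. For $\ell\nmid Np$, the product of the Hecke parameters of the family is $d_\ell=\varepsilon(\ell)\ell^{-1}t^{s(\ell)}$, with $\varepsilon(\ell)$ a root of unity. Then the elements $b_\ell=a_\ell^2/d_\ell$ form a family.
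\end{example}

\begin{example}\label{hilbert}
Let $F$ be general. An irreducible component of the cuspidal nearly ordinary Hecke algebra (\cite{H2}) is finite and surjective over a component of the weight space. Take a classical point $x_0$ on it. Consider the line in the weight space obtained by multiplying the weight of $x_0$ by the character of the diagonal torus at $v$ which sends $\mathrm{diag}(z_1,z_2)$ to $t^{s}$, where $z_1z_2^{-1}\gamma^{-s}$ is a root of unity. By the going-down theorem there is an irreducible curve through $x_0$ over this line. We call it a subfamily along which the weight varies only at $v$. By Hida's control theorem it is a family in our sense, after enlarging $O$. Passing from $k$ to $k+1$ raises the weight at the embedding which induces $v$ by $2$, and the level at the other places above $p$ is bounded and is included in $\n$.
\end{example}

A nonzero element of $\J$ vanishes at only finitely many points, as one sees by applying the Weierstrass preparation theorem to its norm. We will use this constantly.

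\begin{lemma}\label{basic}
\begin{enumerate}
\item If a family has no CM, then only finitely many $\pi_{k,\zeta}$ have CM.
\item Let $z_1,\dots,z_h\in\J$ take algebraic values at all the arithmetic points. If they are algebraically dependent over $\Qpb$, then they are so over $\Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The possible CM fields are unramified outside $\n v\infty$, so there are finitely many of them. If one of them occurs infinitely often, then $b_\q$ has infinitely many zeros for each $\q$ inert in it, and so $b_\q=0$.

(2) Write a relation as $\sum\lambda_iP_i$, where the $\lambda_i\in\Qpb$ are linearly independent over $\Qb$ and the $P_i$ are nonzero polynomials over $\Qb$. Then $P_1(z_1,\dots,z_h)$ vanishes at all the arithmetic points, hence is zero. Take the product of the Galois conjugates of $P_1$.
\end{proof}

\section{Eigenforms which satisfy a given relation}
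In this section we fix a weight $(k_\sigma)$, distinct primes $\q_1,\dots,\q_r$ not dividing $p$, and a nonzero polynomial $P\in\Q[B_1,\dots,B_r]$. The implied constants may depend on everything except $m$.

\subsection{The kernel of a Hecke operator}\label{kernel}
Let $\m$ be an ideal prime to $v\q_1\cdots\q_r$. For $m\geq2$ let $K_m\subset SL_2(\Z_p)$ and $\Gamma_m\subset SL_2(O_F)$ be the principal congruence subgroups of level $p^m$ and $\m v^m$ respectively. Put $K=K_2$ and $\Gamma=\Gamma_2$. The group $K$ is uniform of dimension $3$, and $\Gamma$ is torsion free. Let $\Delta$ be the group of the elements of $SL_2(F)$ which are integral outside $\q_1,\dots,\q_r$ and congruent to $1$ modulo $\m v^2$. Using $v$, we have $\Gamma\subset\Delta\subset K$. By strong approximation,
\[\Gamma/\Gamma_m=K/K_m,\qquad \Delta/\Gamma=\prod_{i=1}^r SL_2(F_{\q_i})/SL_2(O_{F_{\q_i}}).\]

Let $T_\q$ be the spherical Hecke operator of $SL_2(F_\q)$ attached to $\mathrm{diag}(\varpi_\q,\varpi_\q^{-1})$. On the spherical vector of an eigenform it acts by $N\q\cdot b_\q-N\q-1$. So the operator
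\[\mathbf{b}_\q=(T_\q+N\q+1)/N\q\]
acts by $b_\q$. The Hecke algebra of the pair $(\Delta,\Gamma)$ is the polynomial ring $\Q[\mathbf{b}_{\q_1},\dots,\mathbf{b}_{\q_r}]$, and it has the basis of double cosets $T_\delta=[\Gamma\delta\Gamma]$. Put $\mathbf{P}=P(\mathbf{b}_{\q_1},\dots,\mathbf{b}_{\q_r})$. These operators act on $H^\ast(\Gamma_m,W)$, where $W=\bigotimes_\sigma\mathrm{Sym}^{k_\sigma-2}\Cm^2$. The representation $W$ of $\Delta$ is defined over $\widetilde F$.

We lift these operators to complexes. By Borel-Serre, $\Z$ has a finite resolution $F_\bullet$ by finitely generated free $\Z[\Gamma]$-modules. For $\delta\in\Delta$, the complex $\Z[\Gamma\delta\Gamma]\otimes_{\Z[\Gamma]}F_\bullet$ is a resolution of $\Z[\Gamma\delta\Gamma/\Gamma]$. So the map $\Z\ra\Z[\Gamma\delta\Gamma/\Gamma]$ which sends $1$ to the sum of the cosets lifts to a $\Gamma$-equivariant map
\[F_\bullet\ra\Z[\Gamma\delta\Gamma]\otimes_{\Z[\Gamma]}F_\bullet.\]
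For every $\Delta$-module $V$, this gives an endomorphism $\widetilde T_\delta$ of $C^\bullet(V)=\Hom_\Gamma(F_\bullet,V)$ which induces $T_\delta$ on $H^\ast(\Gamma,V)$. After choosing bases, each $C^i(V)$ is a power of $V$, the differentials are matrices over $\Z[\Gamma]$, and $\widetilde T_\delta$ is a matrix with entries in $\Z[\Gamma\delta\Gamma]$. These matrices do not depend on $V$. By linearity we get a lift $\widetilde{\mathbf P}$ of $\mathbf{P}$. Taking $V_m=W\otimes\Cm[K/K_m]$, we obtain $H^\ast(\Gamma_m,W)$ with its Hecke action, by Shapiro's lemma.

We need the following theorem of Harris.
\begin{theorem}[\cite{Ha}, see also \cite{BLLS}]\label{harris}
Let $M$ be a finitely generated $\Z_p[[K]]$-module of rank $\rho$. Then the coinvariants of $M$ satisfy
\[\dim_{\Q_p}M_{K_m}[1/p]=\rho\,[K:K_m]+O(p^{2m}).\]
\end{theorem}
Consequently, if $A$ is a matrix over $\Qb[K]$, the linear map which $A$ induces between powers of $\Cm[K/K_m]$ has rank $\rho_Ap^{3m}+O(p^{2m})$ for some constant $\rho_A$. Indeed, by restriction of scalars and clearing denominators we may assume that the entries lie in $\Z[K]$, and then we apply the theorem to the cokernel of $A$.

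\begin{proposition}\label{bound}
The kernel and the cokernel of $\mathbf{P}$ on $H^\ast(\Gamma_m,W)$ have dimension $O(p^{2m})$.
\end{proposition}
\begin{proof}
Let $n_m$ be their common dimension. The total dimension of the cohomology of the cone of $\widetilde{\mathbf P}$ on $C^\bullet(V_m)$ is $2n_m$. The differentials of this cone are matrices over $\Qb[K]$ which do not depend on $m$. Therefore
\[n_m=\rho\, p^{3m}+O(p^{2m})\]
for some constant $\rho$, and it suffices to prove that $n_m=o(p^{3m})$.

Let $H_m\subset H^d(\Gamma_m,W)$ be the cuspidal cohomology. On it the $\mathbf{b}_{\q_i}$ are commuting self-adjoint operators. By Harder's description \cite{Har}, the rest of $H^\ast(\Gamma_m,W)$ is accounted for by the cohomology of the cusps and by the invariant differential forms. The invariant forms and each single cusp contribute a space of bounded dimension. There are $O(p^{2m})$ cusps, since the stabilizer in $\Gamma$ of a cusp has an image of order $\gg p^m$ in $K/K_m$. So $H_m$ has codimension $O(p^{2m})$ in $H^\ast(\Gamma_m,W)$. Since $\Gamma$ has nonzero Euler characteristic, $\dim H_m$ is asymptotic to a positive multiple of $p^{3m}$.

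Let $\delta\notin\Gamma$. The finitely many elements of $\Gamma\delta\Gamma$ which occur in $\widetilde T_\delta$ are different from $1$. For large $m$ they are not in $K_m$, so they have trace zero on $\Cm[K/K_m]$ and on $V_m$. Hence the Lefschetz number of $T_\delta$ on $H^\ast(\Gamma_m,W)$ is zero. The eigenvalues of $T_\delta$ are bounded independently of $m$, because $\Delta$ acts unitarily on $\Cm[K/K_m]$ and thus $\widetilde T_\delta$ has bounded norm. It follows that
\[\mathrm{tr}(T_\delta\,|\,H_m)=O(p^{2m}).\]

Let $\nu_m$ be the probability measure on $\R^r$ which counts the joint eigenvalues of the $\mathbf{b}_{\q_i}$ on $H_m$. These measures are supported in a fixed compact set. Viewing $T_\delta$ as a polynomial function on $\R^r$, we have shown that $\int T_\delta\,d\nu_m\ra0$ for all $\delta\notin\Gamma$. So $\nu_m$ converges weakly to the product of the spherical Plancherel measures of the groups $SL_2(F_{\q_i})$, which is absolutely continuous (cf. \cite{Se}, section 2). The closed set $\{P=0\}$ has measure zero for it. Therefore $\nu_m(\{P=0\})\ra0$, and $n_m=o(p^{3m})$.
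\end{proof}

\subsection{Counting eigenforms}
Let $\n$ be an ideal prime to $v\q_1\cdots\q_r$. Consider the eigenforms $\pi$ of weight $(k_\sigma)$ and of conductor dividing $\n v^\infty$ such that
\begin{itemize}
\item $\pi_v$ is a principal series whose ratio has conductor dividing $p^m$;
\item $P(b_{\q_1}(\pi),\dots,b_{\q_r}(\pi))=0$.
\end{itemize}
Let $\mathcal{S}_m$ be the set of the systems $(b_\q(\pi))_{\q\nmid p\n}$ which arise from them.

\begin{proposition}\label{count}
We have $\sharp\mathcal{S}_m=O(p^m)$.
\end{proposition}
\begin{proof}
Choose finite ideles $u_1,\dots,u_h$ which represent the narrow class group of $F$, with component $1$ at almost all places, in particular at the divisors of $p\q_1\cdots\q_r$. Put $g_j=\mathrm{diag}(u_j,1)$. Choose $\m$ as in subsection \ref{kernel}, so divisible that, outside $v$, the principal congruence subgroup of $SL_2$ of level $\m$ is contained in each $g_jK_1(\n)g_j^{-1}$.

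Let $\pi$ be as above, with holomorphic new vector $\varphi^v\otimes\varphi_v$. By strong approximation, there is a $j$ such that the function $g\mapsto(\varphi^v\otimes\varphi_v)(gg_j)$ is nonzero on $SL_2(\A_F)$. Consider the map which sends $\xi\in\pi_v$ to the function $g\mapsto(\varphi^v\otimes\xi)(gg_j)$ on $SL_2(\A_F)$. It is nonzero and $SL_2(\Q_p)$-equivariant. It sends the $K_{m+1}$-invariant vectors to holomorphic cusp forms of level $\Gamma_{m+1}$, on which $\mathbf{b}_\q$ acts by $b_\q(\pi)$ for almost all $\q$, including $\q_1,\dots,\q_r$.

The restriction of $\pi_v$ to $SL_2(\Q_p)$ is semisimple, so our map is injective on some irreducible summand $\tau$. The space $\pi_v$ is the sum of the translates of $\tau$ by the elements $\mathrm{diag}(a,1)$, where $a$ runs through at most $8$ representatives of $\Q_p^\times/\Q_p^{\times2}$ of valuation $0$ or $1$. The conjugates of $K_m$ by these elements contain $K_{m+1}$. Therefore
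\[8\dim\tau^{K_{m+1}}\geq\dim\pi_v^{K_m}=\sharp\,\mathbb{P}^1(\Z/p^m\Z)>p^m.\]
By the Eichler-Shimura embedding, each element of $\mathcal{S}_m$ thus gives a subspace of dimension at least $p^m/8$ in the kernel of $\mathbf{P}$ on $H^d(\Gamma_{m+1},W)$. Different elements differ at infinitely many $\q$ by (E3), so these subspaces are linearly independent. We conclude by Proposition \ref{bound}.
\end{proof}

\begin{corollary}\label{small}
Suppose that a family satisfies $P(b_{\q_1},\dots,b_{\q_r})=0$. Then for every $k\geq c$, the degree $[L_{k,\zeta}:\Q(\zeta)]$ is bounded independently of $\zeta$.
\end{corollary}
\begin{proof}
Let $\zeta$ have large order $p^m$, put $\pi=\pi_{k,\zeta}$, and let $L$ be the field generated over $\widetilde F$ by the $b_\q(\pi)$. Since $P$ has rational coefficients, (E2) shows that $\pi^g$ gives an element of $\mathcal{S}_{m+c}$ for each $g\in\Gal(\Qb/\widetilde F)$. Hence
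\[[L:\widetilde F]\leq\sharp\mathcal{S}_{m+c}=O(p^m).\]
Let $\mu$ be the ratio of $\pi_v$. If $g$ fixes $L$, then $\pi^g$ is a twist of $\pi$ by (E3), so $g\circ\mu=\mu^{\pm1}$. Now $\mu(\gamma)\in\mup$ has order at least $p^{m-c-2}$. So $[L(\zeta):L]\leq2p^{c+2}$, and $[L_{k,\zeta}:\Q]=O(p^m)$. Since $[\Q(\zeta):\Q]\geq p^m/2$, the corollary follows.
\end{proof}

\section{Growth of Hecke fields}
\begin{theorem}\label{growth}
Consider a family without CM. Then for all but finitely many $k$, the degree $[L_{k,\zeta}:\Q(\zeta)]$ tends to infinity with the order of $\zeta$.
\end{theorem}

We argue by contradiction. In the rest of this section we assume that there is an infinite set $\mathcal{K}$ of integers $k\geq c$ with the following property: for each $k\in\mathcal{K}$ there is a number $D_k$ such that
\begin{equation}\label{hyp}
[L_{k,\zeta}:\Q(\zeta)]\leq D_k\quad\textrm{for infinitely many }\zeta.
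\end{equation}
Fix two elements $k_1<k_2$ of $\mathcal{K}$, and put $D=D_{k_1}$ and $\kappa=k_2-k_1$. We will show that each $b_\q$ satisfies an algebraic equation whose coefficients are finite sums of powers $t^s$. The main point is then to bound the number of terms uniformly in $\q$.

\subsection{Algebraic equations for the Hecke eigenvalues}
\begin{lemma}\label{sums}
For each $C>0$ there is an integer $h$ with the following property. For any $\zeta\in\mup$, an element of $\Z[\zeta]$ all of whose conjugates have absolute value at most $C$ is a sum of at most $h$ numbers of the form $\pm\zeta^j$.
\end{lemma}
\begin{proof}
We may assume that $\zeta$ has order $p^m>1$. Let $\|z\|^2$ be the mean of $|z'|^2$ over the conjugates $z'$ of $z$. The decomposition
\[\Z[\zeta]=\bigoplus_{0\leq j<p^{m-1}}\Z[\mu_p]\,\zeta^j\]
is orthogonal for this quadratic form, since $\zeta^j$ has trace zero over $\Q(\mu_p)$ when $p^{m-1}\nmid j$. A nonzero algebraic integer has $\|z\|\geq1$. So our element has at most $C^2$ nonzero coordinates. Each of them lies in the finite set of the $z\in\Z[\mu_p]$ with $\|z\|\leq C$.
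\end{proof}

\begin{theorem}[Monsky \cite{Mo}, section 2; see also \cite{Ser}]\label{monsky}
Let $G\in\Z_p[[Y_0-1,\dots,Y_h-1]]$. The set of zeros of $G$ in $\mup^{h+1}$ is a finite union of cosets $\xi\cdot(\mathcal{L}\otimes\mup)$, where $\xi\in\mup^{h+1}$ and $\mathcal{L}$ is a direct summand of $\Z_p^{h+1}$.
\end{theorem}

Let $\overline{\Z}$ be the ring of algebraic integers. For an integer $k$ put $y_k=\gamma^{-k}t$, so that $x_{k,\zeta}(y_k^s)=\zeta^s$ for all $s\in\Z_p$.

\begin{proposition}\label{integral}
Let $k\in\mathcal{K}$ and $\q\nmid p\n$. Then $\beta=N\q^{ck}b_\q\in\J$ is a root of a monic polynomial of degree at most $D_k$ over the ring $\overline{\Z}[y_k^s:s\in\Z_p]$.
\end{proposition}
\begin{proof}
Write $y=y_k$. For $\zeta$ as in (\ref{hyp}), consider the minimal polynomial of $x_{k,\zeta}(\beta)$ over $\Q(\zeta)$. By (E1) and (E2), its coefficients lie in $\Z[\zeta]$ and their conjugates are bounded independently of $\zeta$. We apply Lemma \ref{sums} to them. There are only finitely many possible degrees and patterns of signs, so we find one polynomial
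\[\Phi(B;Y_1,\dots,Y_h)=B^e+\sum_{j=1}^h\epsilon_jY_jB^{i_j},\qquad\epsilon_j=\pm1,\quad i_j<e\leq D_k,\]
with the following property. For infinitely many $\zeta$ there are powers $\eta_1,\dots,\eta_h$ of $\zeta$ such that $\Phi(x_{k,\zeta}(\beta);\eta_1,\dots,\eta_h)=0$.

The module $\I[1/p]$ is free over the principal ideal domain $\Z_p[[y-1]][1/p]$. Let $G(y,Y_1,\dots,Y_h)$ be the determinant of the multiplication by $\Phi(\beta;Y_1,\dots,Y_h)$, multiplied by a power of $p$ so that it has integral coefficients. It vanishes at all our points $(\zeta,\eta_1,\dots,\eta_h)$. By Theorem \ref{monsky}, infinitely many of them lie in a coset $\xi\cdot(\mathcal{L}\otimes\mup)$ on which $G$ vanishes.

Take one of these points for which the order $p^m$ of $\zeta$ exceeds the order of $\xi$. Dividing it by $\xi$, we get an element of $\mathcal{L}\otimes\mu_{p^m}$ whose first coordinate has order exactly $p^m$. So $\mathcal{L}$ contains a vector $(1,s_1,\dots,s_h)$. Hence there are $\xi'_j\in\mup$ such that the power series $G(y,\xi_1'y^{s_1},\dots,\xi_h'y^{s_h})$ vanishes for all $y\in\mup$, and therefore is zero.

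This means that $\Phi(\beta;\xi_1'y^{s_1},\dots,\xi_h'y^{s_h})$ is a zero divisor in $\I\otimes_{\Z_p}\Qpb$. This ring is a product of domains which are permuted transitively by $\Gal(\Qpb/\Q_p)$, and one of them is $\J$. After replacing the $\xi_j'$ by conjugates, we get $\Phi(\beta;\xi_1'y^{s_1},\dots,\xi_h'y^{s_h})=0$ in $\J$.
\end{proof}

The elements $t^s$ are linearly independent over $\Qpb$, since they restrict to distinct characters of $\mup$. So the ring $R=\Qpb[t^s:s\in\Z_p]\subset\J$ is a filtered union of Laurent polynomial rings, and in particular it is integrally closed. By Proposition \ref{integral}, the minimal polynomial of $b_\q$ over the fraction field of $R$ has the form
\[M_\q(B)=B^{e}+\sum_{i=0}^{e-1}\ \sum_{s\in S_\q}c_{i,s}\,t^sB^i,\qquad e\leq D,\quad c_{i,s}\in\Qpb.\]
Here $S_\q\subset\Z_p$ is the finite set of the $s$ for which some $c_{i,s}$ is nonzero, and we put $c_{i,s}=0$ for $s\notin S_\q$. The polynomial $M_\q$ does not depend on $k$. When we write it in the variable $y_k$, its coefficients become $c_{i,s}\gamma^{ks}$.

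\subsection{The exponents}
\begin{proposition}\label{weil}
Let $s\in S_\q$. Then $\gamma^s$ is an algebraic number, and all its complex conjugates have absolute value $1$. For every non-archimedean additive valuation $\lambda$ of $\Qb$ we have
\[|\lambda(\gamma^s)|\leq cD\,\lambda(N\q).\]
\end{proposition}
\begin{proof}
Let $k\in\mathcal{K}$. By Proposition \ref{integral}, the roots of $M_\q$ multiplied by $N\q^{ck}$ are integral over $\overline{\Z}[y_k^s:s\in\Z_p]$. This ring is integrally closed in $R$, because integral closure commutes with passing to Laurent polynomials. Hence
\begin{equation}\label{den}
N\q^{ckD}\,c_{i,s}\gamma^{ks}\in\overline{\Z}\qquad\textrm{for all }i,s\textrm{ and all }k\in\mathcal{K}.
\end{equation}
Choose $i$ with $c_{i,s}\neq0$. Taking $k=k_1,k_2$, we see that $\gamma^s$ and $c_{i,s}$ are algebraic. Applying $\lambda$ to (\ref{den}), dividing by $k$ and letting $k$ tend to infinity, we get
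\[\lambda(\gamma^s)\geq-cD\,\lambda(N\q).\]

Let $\iota\in\Gal(\Qb/\Q)$ be any conjugate of the complex conjugation. Consider the polynomial
\[M^\ast(B)=B^e+\sum_{i,s}\iota(c_{i,s}\gamma^{ks})\,y_k^{-s}B^i.\]
Since $\iota$ inverts $\zeta$ and fixes the totally real number $x_{k,\zeta}(b_\q)$, we have
\[x_{k,\zeta}(M^\ast(b_\q))=\iota\big(x_{k,\zeta}(M_\q(b_\q))\big)=0\]
for all $\zeta$ of order at least $p^c$. So $M^\ast(b_\q)=0$, and thus $M^\ast=M_\q$. In other words,
\[\iota(c_{i,s}\gamma^{ks})=c_{i,-s}\gamma^{-ks}.\]
In particular $S_\q=-S_\q$, which gives the other inequality for $\lambda(\gamma^s)$. Dividing the identity for $k_2$ by that for $k_1$, we get $\iota(\gamma^{\kappa s})=\gamma^{-\kappa s}$. As $\iota$ is arbitrary, all the conjugates of $\gamma^s$ have absolute value $1$.
\end{proof}

\begin{proposition}\label{field}
There is a finite extension $E$ of $\Q(\mup)$ which contains $\gamma^{\kappa s}$ for all $\q\nmid p\n$ and all $s\in S_\q$.
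\end{proposition}
\begin{proof}
Let $k\in\mathcal{K}$, and write all the polynomials $M_\q$ in the variable $y_k$. The group $\mathcal{G}=\Gal(\Qb/\Q(\mup))$ acts on their coefficients. Suppose that $g\in\mathcal{G}$ fixes $L_{k,\zeta}$ for infinitely many $\zeta$. Then $(gM_\q)(b_\q)$ vanishes at these points $x_{k,\zeta}$, so it is zero. Hence $gM_\q=M_\q$ for every $\q$.

By (\ref{hyp}), among any $D_k+1$ elements of $\mathcal{G}$ there are two which agree on $L_{k,\zeta}$ for infinitely many $\zeta$. So the stabilizer of the collection $(M_\q)_\q$ has index at most $D_k$ in $\mathcal{G}$. Thus the numbers $c_{i,s}\gamma^{ks}$, for all $\q,i,s$, generate a finite extension $E_k$ of $\Q(\mup)$. We take $E=E_{k_1}E_{k_2}$.
\end{proof}

\begin{corollary}\label{terms}
There are an integer $J$ and a set $\mathcal{Q}$ of primes of $F$ of positive density such that $\sharp S_\q\leq J$ for all $\q\in\mathcal{Q}$.
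\end{corollary}
\begin{proof}
For a prime $\ell\neq p$, the number of places of $\Q(\mup)$ above $\ell$ is the index in $\Z_p^\times$ of the closed subgroup generated by $\ell$. This index is constant when $\ell$ lies in a small neighborhood of an element of infinite order. The cyclotomic character of $F$ has open image. So by Chebotarev's theorem, there are an integer $h$ and a set $\mathcal{Q}$ of positive density such that for $\q\in\mathcal{Q}$, the norm $\ell=N\q$ is a prime which is unramified in $E$ and has at most $h$ places of $E$ above it.

Let $\q\in\mathcal{Q}$ and $s\in S_\q$. By Proposition \ref{weil}, the number $\gamma^{\kappa s}\in E$ is a unit outside $\ell$, and its valuations at the places above $\ell$ are integers of absolute value at most $\kappa cD$. Suppose that $s$ and $s'$ give the same valuations. Then $\gamma^{\kappa(s-s')}$ is an algebraic unit all of whose conjugates have absolute value $1$. By Kronecker's theorem it is a root of unity. As $1+2p\Z_p$ is torsion free, we get $s=s'$. Hence we can take $J=(2\kappa cD+1)^h$.
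\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
Put $h=(D+1)J+1$ and fix $\zeta_0$ of order $p^c$. By Lemma \ref{basic} (1), there are distinct integers $l_1,\dots,l_h\geq c$ such that the eigenforms $\pi_a=\pi_{l_a,\zeta_0}$ have no CM. For $1\leq e\leq D$ let $\mathcal{V}_e$ be the affine variety with coordinates
\[C_{i,j},\quad U_j,\quad B_a\qquad(0\leq i<e,\ 1\leq j\leq J,\ 1\leq a\leq h),\]
defined by the equations
\[B_a^e+\sum_{i,j}C_{i,j}U_j^{l_a}B_a^i=0\qquad(1\leq a\leq h).\]
It is finite over the space of the $C_{i,j}$ and $U_j$, so its dimension is $(e+1)J<h$. Hence there is a nonzero polynomial $Q(B_1,\dots,B_h)$ which vanishes on all the $\mathcal{V}_e$.

Let $\q\in\mathcal{Q}$. Evaluating $M_\q(b_\q)=0$ at $x_{l_a,\zeta_0}$, we get
\[b_\q(\pi_a)^e+\sum_{i=0}^{e-1}\ \sum_{s\in S_\q}(c_{i,s}\zeta_0^s)\,(\gamma^s)^{l_a}\,b_\q(\pi_a)^i=0\qquad(1\leq a\leq h).\]
Since $\sharp S_\q\leq J$, this gives a point of $\mathcal{V}_e$. So $Q(b_\q(\pi_1),\dots,b_\q(\pi_h))=0$ for all $\q\in\mathcal{Q}$, which contradicts Lemma \ref{cheb}.
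\end{proof}

\section{Algebraic independence}
\subsection{Hida families}
\begin{theorem}\label{indep}
In a family without CM, the elements $b_\q$ for $\q\nmid p\n$ are algebraically independent over $\Qpb$.
\end{theorem}
\begin{proof}
Otherwise they satisfy a nontrivial relation over $\Q$, by Lemma \ref{basic} (2). By Corollary \ref{small}, the degrees $[L_{k,\zeta}:\Q(\zeta)]$ are then bounded for every $k\geq c$. This contradicts Theorem \ref{growth}.
\end{proof}

We can adjoin further functions whose size at the arithmetic points depends only on $k$.

\begin{proposition}\label{extra}
Consider a family without CM. Let $z_1,\dots,z_h\in\J$ be such that each $x_{k,\zeta}(z_j)$ is algebraic, of complex absolute value $A_jR_j^k$, where $A_j,R_j>0$ do not depend on $(k,\zeta)$. Assume that $R_1,\dots,R_h$ are multiplicatively independent. Then the $z_j$ and the $b_\q$ together are algebraically independent over $\Qpb$.
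\end{proposition}
\begin{proof}
Fix $\q_1,\dots,\q_r$, and let $I\subset\Qb[Z_1^{\pm1},\dots,Z_h^{\pm1},B_1,\dots,B_r]$ be the ideal of the relations between the $z_j$ and the $b_{\q_i}$. By Lemma \ref{basic} (2), it suffices to show that $I=0$. For $P\in I$ and $k\geq c$ put
\[(\theta_kP)(Z,B)=\overline{P}\big(A_1^2R_1^{2k}Z_1^{-1},\dots,A_h^2R_h^{2k}Z_h^{-1},B\big),\]
where the bar denotes complex conjugation of the coefficients. The numbers $A_j^2R_j^{2k}$ are algebraic. The value of $\theta_kP$ at $x_{k,\zeta}$ is the complex conjugate of the value of $P$, so it is zero for infinitely many $\zeta$. Hence $\theta_kP\in I$. Applying this twice, we find that $I$ is stable under
\[\theta_k\theta_{k+1}:\ P(Z,B)\longmapsto P(R_1^2Z_1,\dots,R_h^2Z_h,B).\]
Write $P=\sum_\nu Z^\nu P_\nu(B)$. The eigenvalues $\prod_jR_j^{2\nu_j}$ are distinct, so each term $Z^\nu P_\nu(B)$ lies in $I$. By Theorem \ref{indep}, every $P_\nu$ is zero.
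\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1) and (3)]
(1) We use the notation of Example \ref{elliptic}. At $x_{k,\zeta}$, the element $t^{s(\ell)}$ takes the value $\ell^k$ times a root of unity, and $a_p$ takes a value of absolute value $p^{(k-1)/2}$. By Proposition \ref{extra}, the elements
\[t^{s(\ell)}\ \ (\ell\neq p),\qquad a_p,\qquad b_\ell\ \ (\ell\nmid Np)\]
are algebraically independent over $\Qpb$. Let $\mathcal{F}$ be the field generated over $\Qpb$ by $a_p$ and the $t^{s(\ell)}$. Since $a_\ell^2=d_\ell b_\ell$ with $d_\ell\in\mathcal{F}^\times$, the $a_\ell$ for $\ell\nmid Np$ are algebraically independent over $\mathcal{F}$. The factorization of the integer $\gamma$ into primes expresses $t=1+X$ as a nonconstant monomial in the $t^{s(\ell)}$. So $X$ and $a_p$ are algebraically independent elements of $\mathcal{F}$. This proves (1).

(3) The statement for the subfamilies is Theorem \ref{indep}. Consider a whole component without CM. There are finitely many possible CM fields, and each defines a proper closed subset of it. The classical points are Zariski dense, so one of them, say $x_0$, has no CM. Then the subfamily through $x_0$ of Example \ref{hilbert} has no CM. A relation on the component would restrict to a relation on this subfamily.
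\end{proof}

\subsection{The eigencurve}
Now let $F=\Q$, and let $\mathcal{C}$ be a reduced irreducible component of the cuspidal eigencurve of tame level $N$ (\cite{CM}, \cite{Bu}). After enlarging $O$, we may assume that it is geometrically irreducible. It lies over an open disc $\mathcal{W}$ of the weight space, with coordinate $X$. The functions $U_p$ and $b_\ell$ on $\mathcal{C}$ are bounded by $1$. The image of $\mathcal{C}$ in the spectral curve is the zero locus of a Fredholm series $1+\sum_{j\geq1}c_jZ^j$ with $c_j\in\mathcal{O}(\mathcal{W})$, where $Z=U_p^{-1}$. One says that $\mathcal{C}$ has \emph{finite degree} if this series is a polynomial. Besides Coleman's theorem that a point of weight $k$ and slope less than $k-1$ is classical (\cite{Co}), we use the following two results.

\begin{theorem}[Hattori-Newton \cite{HN}]\label{hn}
If $\mathcal{C}$ has finite degree, then $\mathcal{C}\ra\mathcal{W}$ is finite.
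\end{theorem}

\begin{theorem}[Fu \cite{Fu}, the case of one factor $SL_2$]\label{fu}
Let $K\subset SL_2(\Z_p)$ be a uniform open subgroup, and $M$ a finitely generated right $\Z_p[[K]]$-module of rank zero. Then the dimension of $M\otimes_{\Z_p[[K]]}\mathrm{Sym}^{k}\Q_p^2$ is bounded independently of $k$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} (2)]
Suppose first that $\mathcal{C}$ has finite degree. By Theorem \ref{hn} it is finite flat over $\mathcal{W}$. The characteristic polynomial of a function on $\mathcal{C}$ which is bounded by $1$ has its coefficients in $\Lambda$. So all the elements of the algebra $\I=\Lambda[b_\ell:\ell\nmid Np]$ are integral of bounded degree over $\Lambda$. Hence $\I$ lies in the integral closure of $\Lambda$ in a finite extension of its fraction field, and it is finite over $\Lambda$. The norm of $U_p$ is an element of $\Lambda$ without zeros, so it has constant valuation. Thus the slopes on $\mathcal{C}$ are bounded. For large $k$ and $\zeta$ of large order, the points of $\mathcal{C}$ above $\gamma^k\zeta$ are therefore classical cusp forms of finite slope. Their components at $p$ are principal series with one unramified inducing character. So the $b_\ell\in\I$ form a family, and we apply Theorem \ref{indep}.

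Suppose now that $\mathcal{C}$ has infinite degree, and that $b_{\ell_1},\dots,b_{\ell_r}$ are algebraically dependent. As in Lemma \ref{basic} (2), there is a nonzero polynomial $P$ over $\Q$ such that $P(b_{\ell_1},\dots,b_{\ell_r})$ vanishes at all the classical points of $\mathcal{C}$. We use subsection \ref{kernel} with $\m=(N)$. The group $\Gamma$ is free, so we can take $F_\bullet$ of length one. Then the cokernel of $\mathbf{P}$ on $H^1(\Gamma,V)$ is the cokernel of the map
\[C^1(V)\oplus C^0(V)\ra C^1(V)\]
given by $\widetilde{\mathbf P}$ and the differential. After scaling $P$, this is a matrix over $\Z[K]$. Let $M$ be its cokernel over $\Z_p[[K]]$. By Proposition \ref{bound} for the trivial representation $W$ and by Theorem \ref{harris}, $M$ has rank zero. By Theorem \ref{fu}, the cokernel of $\mathbf{P}$ on $H^1(\Gamma,\mathrm{Sym}^{k-2})$, and hence also its kernel, has dimension bounded independently of $k$.

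So the cuspidal eigenforms of weight $k$ on $\Gamma_1(Np^2)$ which satisfy $P=0$ give a bounded number of systems $(b_\ell)_\ell$. By (E3), the newforms giving one system are twists of each other by characters of bounded conductor. Each newform gives at most two nonzero eigenvalues of $U_p$. Thus the number of values of $U_p$ at the classical points of $\mathcal{C}$ above $t=\gamma^k$ is bounded independently of $k$.

On the other hand, infinitely many $c_j$ are nonzero, and each of these has finitely many zeros in the uncountable compact set $\gamma^{\Z_p}$. So there is an $s\in\Z_p$ such that $U_p$ takes infinitely many values on the fiber of $\mathcal{C}$ above $\gamma^s$. Take any number $h$ of points of this fiber with distinct values of $U_p$. Near each of them the map $\mathcal{C}\ra\mathcal{W}$ is finite and surjective onto a neighborhood of $\gamma^s$. Hence for every integer $k$ which is $p$-adically close to $s$, there are $h$ points above $\gamma^k$ with distinct values of $U_p$ and with the same slopes as the chosen points. For large $k$ they are classical. As $h$ is arbitrary, this is a contradiction.
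\end{proof}

\begin{remark}\label{higher}
It is natural to expect the analogue of Theorem \ref{main} for the components with large Galois image of the eigenvarieties of \cite{Sh}, for every $n$. Our proof does not give this. For a unitary group in $n$ variables, the count of section 3 would allow $p^{(n(n+1)/2-2)m}$ eigenforms to satisfy a relation, while the cyclotomic field still provides only about $p^m$ conjugates. These two numbers agree only for $n=2$. The assumption $F_v=\Q_p$ is needed for the same reason. To go further by this method, one would need a lower bound for $[L_{k,\zeta}:\Q(\zeta)]$ by a large power of the order of $\zeta$.
\end{remark}

\end{document}
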